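\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{quest}[theo]{Question}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rigidity of limit surfaces]{Polylogarithmic rigidity of limit surfaces and limit shapes of random permutations in a diamond}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ points be drawn uniformly from a square standing on one of its corners, and read them as a permutation. Sj\"ostrand showed that this example determines the variational problem for the limit surfaces of all locally uniform random permutations, and he conjectured that its Robinson--Schensted diagram tends to a triangle. We prove that the diagram and the surfaces both stay within polylogarithmic distance of their limits. For all $k$ in the bulk, the $k$th column has length $\sqrt{2n}-k+O(\log^Cn)$, and the surface of every largest union of $k$ decreasing subsequences, whose height is of order $\sqrt n$, is uniformly within $O(\log^Cn)$ of a plane.

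The key ingredient is a description of the optimal unions of all slopes at once. They are the node potentials of an explicit planar network of random nonlinear resistors, and their fluctuations are governed by a weighted spanning tree of that network.
\end{abstract}

\maketitle

\section{Introduction}
A finite set of points in the plane, with distinct abscissas and distinct ordinates, encodes a permutation: read the points from left to right and record their relative heights. A decreasing subsequence is then a chain of points running from north-west to south-east. By Greene's theorem \cite{Greene}, the largest union of $k$ such chains has $\lambda_1+\dots+\lambda_k$ points, where $\lambda_1\ge\lambda_2\ge\dotsb$ are the column lengths of the Robinson--Schensted diagram.

For $n$ uniform points in an axis-parallel square, the diagram has the limit shape of Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK}, and it is very rigid: a column in the bulk fluctuates by only about $\sqrt{\log n}$ \cite{BS}. These results rest on exact formulas for the diagram, which are lost for general densities and which do not tell where the union lies. The location of one longest chain was found by Deuschel and Zeitouni \cite{DZ}, and the width of an optimal union of disjoint paths, a \emph{geodesic watermelon}, was estimated by Basu, Ganguly, Hammond and Hegde \cite{BGHH}.

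Sj\"ostrand \cite{Sj1} treated $k$ of order $\sqrt n$ for an arbitrary density. He viewed the chains as level curves of a surface and proved that, after division by $\sqrt n$, this surface is close in $L^1$ to a maximizer of a variational integral. In \cite{Sj2} he showed that a continuous maximizer exists when the density and its support are bounded. The integrand is built from one unknown function $\Phi$, whose derivative is the limit shape for uniform points in a diamond, and he conjectured that this shape is a triangle \cite[Conj.~3.5]{Sj1}. All error terms in this theory are $o(\sqrt n)$.

The present paper is about the size of those errors. We show that in the diamond they are at most a power of $\log n$, for the diagram as well as for the surface of every maximal union. In particular the conjecture holds. A bound of this form is the best that one expects, since a dense planar array of lines in a random environment is predicted to be \emph{super-rough}, with height variance of order $\log^2n$ \cite{CO,TD,Perret}. We are not aware of any earlier published rate of convergence for Sj\"ostrand's surfaces.

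Several known ideas enter the proof. Our certificates of optimality are a form of Frank's orthogonal families of chains and antichains \cite{Frank}, and our networks are monotone networks in the sense of Minty \cite{Minty}. The particular network is suggested by the box-ball system. For binary random words the numbers of solitons in the different slots are independent geometric variables \cite{FNRW,FG}. For larger alphabets the mean numbers were computed by Kuniba, Lyu and Okado \cite{KLO,KL}. The rates in Lemma~\ref{lm:mean} are theirs, the entropy identity there is a form of their Y-system, and these rates already contain the triangle to first order. Periodic box-ball systems are linearized on tropical Jacobians \cite{IKT} (see \cite{George} for a related construction for dimers), and such Jacobians are tiled by cells indexed by spanning trees \cite{ABKS}. We use no theorem from this theory.

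\section{Terminology and results}\label{sec:results}
A finite planar set is \emph{$k$-decreasing} if it is a union of $k$ decreasing chains, or equivalently if it has no increasing chain of more than $k$ points. A $k$-decreasing subset is \emph{maximal} if it has the largest possible size. As in \cite{Sj1,Sj2}, the \emph{surface} of a finite set $P$ is the function $\kappa_P$ whose value at $(x,y)$ is the size of a longest increasing chain in $P\cap((-\infty,x]\times(-\infty,y])$. Let
\[
\Diamond:=\{(x,y)\,:\,|x-\tfrac12|+|y-\tfrac12|<\tfrac12\}.
\]
Here is our main result.

\begin{theo}\label{th:main}
There is an absolute constant $C$ with the following property. Fix $\eps,a>0$, sample $n$ independent uniform points from $\Diamond$, and let $\lambda_1,\lambda_2,\dotsc$ be the column lengths of their diagram. If $n$ is large, then with probability at least $1-n^{-a}$ the following holds for every integer $k$ with $\eps\le k/\sqrt{2n}\le1-\eps$.
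\begin{itemize}
\item[(a)] $|\lambda_k-(\sqrt{2n}-k)|\le\log^Cn$.
\item[(b)] Every maximal $k$-decreasing subset $P$ satisfies
\[
\sup_{(x,y)\in\Diamond}\bigl|\kappa_P(x,y)-k(x+y-\tfrac12)\bigr|\le\log^Cn .
\]
\end{itemize}
\end{theo}

Since $\Phi'$ is the limit shape of the diamond \cite[Sec.~3.4]{Sj1}, part (a) gives $\Phi'(r)=\sqrt2-r$ for $0<r<\sqrt2$.

The theorem comes from the existence of almost planar optimal surfaces of every slope. We state this on a lattice. Cut each unit cell of $\bbZ^2$ into two \emph{triangles} by its increasing diagonal, and direct the \emph{sides} of the triangles east, north or north-east. A \emph{word} is a map $w:\bbZ\to\{1,\dots,h\}$. The diagonal ending at $(x,y)$ is \emph{occupied} if $y\equiv w_x\pmod h$. We put $o=1$ on occupied diagonals and $o=0$ on all other sides. For a function $u$ on lattice points, $\nabla u$ is its increment along a side. For a function $v$ on triangles, $\nabla v$ is its value to the right of a side minus its value to the left.

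\begin{defi}
Let $u$ be integer valued. We call $(u,v)$ a \emph{dual pair} if, on every side,
\[
\nabla u=0,\ \nabla v\ge o\qquad\text{or}\qquad\nabla u=1,\ 0\le\nabla v\le o\qquad\text{or}\qquad\nabla u\ge2,\ \nabla v=0 .
\]
A \emph{flip} of the pair is a nonempty finite set $A$ of lattice points such that $(u+\one_A,v)$ is a dual pair, or a nonempty finite set $B$ of triangles such that $(u,v+\one_B)$ is a dual pair.
\end{defi}

The level curves of $u$ are decreasing and those of $v$ are increasing. Together they pick up all occupied diagonals, and they cross nowhere else. The definition says that $\nabla v$ is a supergradient at $\nabla u$ of the concave function $i\mapsto o\min(i,1)$ on $[0,\infty)$. Thus $v$ certifies that no finite change of $u$ picks up more points.

\begin{theo}\label{th:planar}
There is an absolute constant $C$ with the following property. Fix $\eps>0$ and an integer $a\ge2$. Let $N$ be large, $L=\sqrt N$ and $h=N^a$, and let $w_1,\dots,w_N$ be independent and uniform in $\{1,\dots,h\}$. With probability at least $1-N/h$, these letters extend to a word which has, for all real $b,d\in[\eps L,L/\eps]$, a dual pair $(u,v)$ without flips such that
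\[
\Bigl|u-\frac{bx}{(b+d)^2}-\frac{by}h\Bigr|\le\log^CN,\qquad
\Bigl|v-\frac{dx}{(b+d)^2}+\frac{dy}h\Bigr|\le\log^CN
\]
throughout the window $[-1,N+1]\times[-1,h+1]$.
\end{theo}

In Section~\ref{sec:why} we collect elementary facts on dual pairs and explain what they suggest. In Section~\ref{sec:network} we show that any network of a certain form produces a word together with dual pairs of many slopes, and in Section~\ref{sec:random} we choose the network so that the word is almost uniformly distributed. Theorem~\ref{th:planar} is proved in Section~\ref{sec:planar} and Theorem~\ref{th:main} in Section~\ref{sec:diamond}. Section~\ref{sec:open} lists open problems. A reader who accepts Theorem~\ref{th:planar} can go directly from Section~\ref{sec:why} to Section~\ref{sec:diamond}.

\section{Why do we need a network?}\label{sec:why}
A variational argument sees a surface only through the number of points it picks up. That number fluctuates by about $\sqrt n$, while a bump of height $A$ should cost about $A^2$ points. One therefore expects such arguments to stop at $A=n^{1/4}$. Instead we compare exact optimizers.

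For two dual pairs $(u,v)$ and $(u',v')$, concavity gives
\begin{equation}\label{eq:mono}
(\nabla u-\nabla u')(\nabla v-\nabla v')\le0\quad\text{on every side.}
\end{equation}
Equality holds on every side if and only if $(u,v')$ and $(u',v)$ are dual pairs too. For a given $\nabla v$ the admissible values of $\nabla u$ form an interval, and for a given $\nabla u$ the admissible values of $\nabla v$ form an interval with integer endpoints. In particular the maximum of two partners of $v$ is a partner of $v$, and likewise for $u$. Finally, summation by parts gives $\sum\nabla u\nabla v=0$ for any functions $u,v$ one of which has finite support. The same holds for the sum over a period if both are doubly periodic.

We extend functions on lattice points affinely to the triangles. A \emph{level line} is always taken at a noninteger level and traversed with the larger values on its left. Two triangles are adjacent if they share a side.

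\begin{lemma}\label{lm:compare}
Let $(u,v)$ and $(U,V)$ be dual pairs.
\begin{itemize}
\item[(a)] Along a level line of $U-u$, the function $V-v$ is nonincreasing.
\item[(b)] A finite connected component of $\{U-u>\ell\}$ or of $\{V-v>\ell\}$ is a flip of $(u,v)$.
\end{itemize}
\end{lemma}
\begin{proof}
A level line crosses a side from its left to its right if $\nabla U>\nabla u$, and in the opposite direction if $\nabla U<\nabla u$. So (a) is \eqref{eq:mono}. If $A$ is a finite component of $\{U-u>\ell\}$, then all terms of $\sum\nabla\one_A\nabla(V-v)=0$ are nonpositive. Hence $\nabla V=\nabla v$ on the sides leaving $A$, where $\nabla(u+\one_A)$ lies between $\nabla u$ and $\nabla U$. The other case is the same with the roles exchanged.
\end{proof}

Suppose that $u$ and $u'$ are both partners of $v$ and of $v'$. On each side at most one of $u-u'$ and $v-v'$ changes, so the point $(u-u',v-v')$ moves by horizontal and vertical steps, like the voltage and current of a resistor with a staircase characteristic. We turn this around: we begin with the staircases and derive the word from them.

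\section{Reading off dual pairs from a network}\label{sec:network}
\subsection{The network}
Fix $h\ge2$ and $D\ge1$. Draw nodes $(b,j)$, $0\le b\le h$, $0\le j\le D$, with $b$ increasing upwards and $j$ to the right. There is a \emph{vertical edge} from $(b-1,j)$ to $(b,j)$ for $1\le b\le h$, and a \emph{horizontal edge} from $(b,d)$ to $(b,d-1)$ for $0<b<h$ and $1\le d\le D$. There are three \emph{terminals}: $X$ is the node $(0,0)$, the rest of the bottom row is merged into $O$, and the top row is merged into $Y$.

Let $[b,d]$ be the face between rows $b-1,b$ and columns $d-1,d$. Rays from the terminals to infinity cut the exterior into three \emph{outer faces}: $F_0$, which consists of all $[b,0]$, then $F_1=[1,1]$, and $F_2$, which consists of all $[b,D+1]$.

For a function $u$ on nodes and a function $v$ on faces, let $\xi_e$ be the increment of $u$ along the edge $e$, and let $\eta_e$ be the value of $v$ to the left of $e$ minus its value to the right. If $u(O)=0=v(F_0)$, summation by parts gives
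\begin{equation}\label{eq:tellegen}
\sum_e\xi_e\eta_e=u(X)v(F_1)-u(Y)v(F_2).
\end{equation}

Each edge carries a \emph{staircase} $S_e\subset\bbR^2$. This is a bi-infinite lattice path of unit east and north steps, with infinitely many of both kinds in both directions. On vertical edges the steps are required to alternate. Reversing an edge changes the signs of $\xi_e$, $\eta_e$ and $S_e$. A \emph{solution at $z=(x,y)\in\bbR^2$} is a pair $(u,v)$ with
\[
u(O)=0,\quad u(X)=x,\quad u(Y)=y,\quad v(F_0)=0,\quad(\xi_e,\eta_e)\in S_e\ \text{ for all }e.
\]

By a \emph{forest} we mean a spanning forest with three trees, one rooted at each terminal. The remaining edges form a spanning tree on the faces, which we root at $F_0$. The edges leaving the tree of a terminal form the path in this dual tree between the two outer faces next to that terminal. In the \emph{canonical orientation}, a forest edge points from parent to child and any other edge has the child face on its left.

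\begin{lemma}\label{lm:marks}
For each triangle $t$ there is a unique way to mark one step of each staircase, and to choose solutions $(u(z),v(t))$ at the interior points $z$ of $t$, such that the following holds.
\begin{itemize}
\item[(M)] The edges whose marked step goes north form a forest. In its canonical orientation, $(\xi_e,\eta_e)$ is an interior point of the marked step if $e$ joins two different trees, and is the south-west endpoint of that step otherwise.
\end{itemize}
The function $v(t)$ is integer valued. On $t$, the value $u_p(z)$ at a node $p$ is an integer plus $0$, $x$ or $y$, according as $p$ is in the tree of $O$, $X$ or $Y$, and $u$ extends continuously to $\bbR^2$. Among the second components of solutions, $v(t)$ is the greatest one with its three outer values. If the outer values of $v(t')-v(t)$ lie in an interval, then all its values do.
\end{lemma}
\begin{proof}
Let $W_e$ be a convex function whose subdifferential has graph $S_e$, and let $W_e^*$ be its conjugate. The solutions at $z$ are the minimizers $u$ of $\sum W_e(\xi_e)$ with the given terminal values, together with their Lagrange multipliers. So they exist, and if $(u,v)$ is one, then so is $(u',v)$ for every minimizer $u'$. By \eqref{eq:tellegen}, $v$ minimizes $\sum W_e^*(\eta_e)$ given its outer values, and $(u,v')$ is a solution for every such minimizer $v'$. Both sums are submodular. Hence their greatest minimizers are increasing functions of the boundary values, and they commute with adding constants.

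Fix $z$ in the interior of $t$. Choose edge functions $\omega,\omega^*$ such that $\omega$ has counterclockwise circulation $1$ around each inner face and $\omega^*$ has net inflow $1$ at each nonterminal node. For small $\delta>0$, solving with translated staircases gives points
\[
(\xi_e+\delta\omega_e,\ \eta_e+\delta\omega_e^*)\in S_e .
\]
Each of them has an integer coordinate. The edges with integer first coordinate contain no cycle and no path between two terminals, since the sum along it would not be an integer. For the same reason, the edges with integer second coordinate separate no set of nodes from the terminals. So the former edges form a forest, and every point is interior to a step, which we mark. For two solutions of the perturbed problem, \eqref{eq:tellegen} applied to their difference has nonnegative terms and sum zero. Thus their first coordinates agree on the forest and their second coordinates agree off it, so they coincide.

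On a forest edge, canonically oriented, the second coordinate exceeds an integer by $\delta$ times the number of nodes beyond that edge. On any other edge with both ends in one tree, the first coordinate exceeds an integer by $\delta$ times the number of faces beyond it. Removing the terms of order $\delta$ gives (M). Conversely, data satisfying (M) can be perturbed back, which proves uniqueness. When $z$ moves in $t$, we keep (M) by moving each tree rigidly with its terminal.

If $u'$ is another minimizer, then $(u',v(t))$ is a solution, and (M) gives $\xi'_e\le\xi_e$ on forest edges. Hence $u'\le u(z)$. In the same way $\eta'_e\le\eta_e$ off the forest, so $v'\le v(t)$. The remaining claims follow from the first paragraph.
\end{proof}

For $z\in\bbZ^2$ let $t(z)$ be the triangle with vertices $z$, $z+(1,0)$ and $z-(0,1)$, and write $v(z):=v(t(z))$. Moving from $z$ into $t(z)$ raises the tree of $X$ and lowers that of $Y$. Canonically oriented edges between different trees point into the former and out of the latter, as one sees by following the dual paths from $F_1$ and $F_2$ to $F_0$. Therefore the marks of $t(z)$ are characterized by the following condition.
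\begin{itemize}
\item[(M$'$)] The north marks form a forest, and some solution at $z$ sits at the south-west endpoint of every marked step, in the canonical orientation.
\end{itemize}
That solution is $(u(z),v(z))$.

\subsection{The word and its dual pairs}
For a node $p$ and a face $f$, we now regard $u_p$ as a function on $\bbZ^2$ and $v_f$ as a function on triangles. Since the vertical staircases are invariant under translation by $(1,1)$, uniqueness gives
\begin{equation}\label{eq:period}
u_{(b,j)}(z+(0,h))=u_{(b,j)}(z)+b,\qquad v_{[b,d]}(t+(0,h))=v_{[b,d]}(t)-d .
\end{equation}

\begin{lemma}\label{lm:word}
There is a word whose occupation numbers $o$ are the jumps of $v_{F_1}$ across diagonals. For this word, $(u_p,v_f)$ is a dual pair whenever $p$ and $f$ are incident. Moreover, $\nabla u_p\le1$ on all sides and $\nabla v_f\le o$ on diagonals.
\end{lemma}
\begin{proof}
Let $t$ and $t'$ be the triangles to the left and right of a side, and let $J=v(t')-v(t)$. Let $K$ be the tree of $X$, $Y$ or $O$ in the forest of $t$, according as the side is horizontal, vertical or diagonal. Along the side, $u$ increases by $\one_K$ in the first two cases and by $1-\one_K$ in the third.

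We claim that $J$ is constant on the faces incident with $K$. At the midpoint $z$ of the side, both $(u(z),v(t))$ and $(u(z),v(t'))$ are solutions, and $\xi_e\notin\bbZ$ on the edges leaving $K$. So $J$ has a constant value $J_0$ along the dual path formed by these edges. The other faces incident with $K$ are inner faces with all their nodes in $K$. Replacing $v(t)$ by $v(t')-J_0$ on them gives a solution with the outer values of $v(t)$, so $J\le J_0$ there by maximality. Exchanging $t$ and $t'$ proves the claim.

The outer values $(J(F_0),J(F_1),J(F_2))$ are thus $(0,0,i)$, $(0,i,0)$ or $(0,i,i)$ in the three cases. Applying \eqref{eq:tellegen} to the difference of solutions on the two sides shows that $i\ge0$. Hence $0\le J\le i$ on all faces. On the faces incident with $K$ we have $J=0$ in the first two cases and $J=i$ in the third. With $o:=i$ on diagonals, these are the required conditions. Finally, $v_{F_1}$ does not jump across horizontal sides, so by \eqref{eq:period} the numbers $o$ in one period of a column add up to $1$.
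\end{proof}

\begin{lemma}\label{lm:noflip}
The pairs in Lemma~\ref{lm:word} have no flips.
\end{lemma}
\begin{proof}
If $(u_p+\one_A,v_f)$ is a dual pair for one face $f$ at $p$, with $A$ finite, then it is one for every face at $p$, by \eqref{eq:mono} and summation by parts. So we may speak of a flip for a node, and likewise for a face. We show that a flip for a node yields a flip for a face with no larger diameter, and that a flip for a face yields a flip for a node with smaller diameter. This is an impossible descent.

Let $A$ be a flip for $p$. Fix $z\in A$ and a triangle $t$ with vertex $z$. The node $p$ is not a terminal, because adding $\one_A$ to $0$, $x$ or $y$ creates a negative increment. Let $q$ be the parent of $p$ in the forest of $t$. On the edge from $q$ to $p$ write $\xi=u_p-u_q$ and $\eta=v_f-v_{f'}$, and put $(i,j)=(\xi(z),\eta(t))$. This is the lower end of a north step. So $\xi\le i$ on the set $W$ of vertices of triangles where $\eta\le j$. Call the sides between $\{\eta\le j\}$ and $\{\eta>j\}$ \emph{walls}. Along a wall $\one_A$ is constant, since $v_f$ and $v_{f'}$ have different jumps there and both are partners of $u_p$ and of $u_p+\one_A$.

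If $A$ meets a wall, it therefore contains a cycle of walls. This cycle encloses a finite component of $\{\eta\le j\}$ or of $\{\eta>j\}$, which is a flip for $f$ or $f'$ by Lemma~\ref{lm:compare}(b). Otherwise let $A'=A\cap W\cap\{\xi=i\}$. All neighbours of $A'$ lie in $W$, and on $W$ we have $u_q+\one_{A'}=\max(u_q,\,u_p+\one_A-i)$. So $A'\ni z$ is a flip for $q$. We repeat the argument with $q$. As we cannot reach a terminal, the first case eventually occurs.

Now let $B\ni t$ be a flip for a face $f$. Then $f\ne F_0$, as $v_{F_0}=0$. Let $f'$ be its parent in the dual tree of $t$, and define $\xi$ and $\eta=v_f-v_{f'}$ by the edge between them. Its marked step goes from some $(i,j)$ to $(i+1,j)$, where $\eta(t)=j$ and $\xi=i$ at a vertex of $t$. So $\eta\le j$ on the set $W$ of triangles having a vertex where $\xi\le i$. As before, $\one_B$ is constant along the level lines $\xi=i+\frac12$. If one of them meets $B$, it is closed and stays in $B$, and it encloses a flip for a node, of smaller diameter. Otherwise $B\cap W\cap\{\eta=j\}\ni t$ is a flip for $f'$, and we repeat.
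\end{proof}

\section{Making the word uniformly random}\label{sec:random}
Let $s=(s_e(i))_{i\in\bbZ}$ give a sequence of steps for each edge, and let $\mathcal T$ be the set of those $s$ for which the edges with $s_e(0)=\text{north}$ form a forest. For $s\in\mathcal T$ we place the staircases so that the steps of index $0$ and the solution $u=v=0$ satisfy (M$'$) at $z=0$. Let $k_e(z)$ be the index of the marked step of $t(z)$, and let $\vartheta_zs\in\mathcal T$ be obtained by shifting each $s_e$ by $k_e(z)$.

Define conductances by $c_e=1$ on vertical edges and
\[
c_e=\frac{d(h+d)}{b(h-b)}\quad\text{on the horizontal edge from $(b,d)$ to $(b,d-1)$.}
\]
In the \emph{random network}, the steps on horizontal edges are independent and go north with probability $c_e/(1+c_e)$, each vertical edge independently gets one of the two alternating sequences with equal probability, and we condition on $\mathcal T$. The forest at $0$ then has probability proportional to the product of its conductances.

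\begin{theo}\label{th:uniform}
If $D=h^4$ and $N\le h$, the letters $w_1,\dots,w_N$ of the random network are within total variation distance $C(\log h)/h$ of independent uniform letters.
\end{theo}

We will show that the word has almost maximal entropy. This takes three lemmas.

\begin{lemma}\label{lm:stationary}
If the $s_e$ are independent with shift-invariant laws, then their law conditioned on $\mathcal T$ is invariant under every $\vartheta_z$.
\end{lemma}
\begin{proof}
The staircases of $\vartheta_zs$ are those of $s$ translated by $-(\xi_e(z),\eta_e(z))$. Hence $\vartheta_{z'}\vartheta_z=\vartheta_{z+z'}$, and $\vartheta_z$ is a bijection of $\mathcal T$. On each of countably many pieces it is a fixed shift.
\end{proof}

We record Kirchhoff's laws in a form that will be used twice. For an edge function $\phi$, let $\psi(b,j)$ be its value on the vertical edge into $(b,j)$, and let $\mu(b,d)$ be $d(h+d)$ times its value on the horizontal edge out of $(b,d)$. Put $\mu=0$ for $b\in\{0,h\}$ or $d\in\{0,D+1\}$. That $\phi$ sums to zero around $[b,d]$, and that $c\phi$ has no divergence at $(b,j)$, read
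\begin{equation}\label{eq:kirchhoff}
\begin{aligned}
d(h+d)\,[\psi(b,d-1)-\psi(b,d)]&=\mu(b,d)-\mu(b-1,d),\\
b(h-b)\,[\psi(b+1,j)-\psi(b,j)]&=\mu(b,j+1)-\mu(b,j).
\end{aligned}
\end{equation}
Write $\Delta_b,\Delta_d$ for second differences. Where both laws hold, eliminating $\psi$ gives
\begin{equation}\label{eq:mu}
\frac{\Delta_b\mu}{d(h+d)}+\frac{\Delta_d\mu}{b(h-b)}=0 .
\end{equation}
Eliminating $\mu$ shows that $\psi$ is harmonic for the conductances $b(h-b)$ between $(b,j)$ and $(b+1,j)$, and $d(h+d)$ between $(b,d-1)$ and $(b,d)$.

Let $\alpha$ be the harmonic function on the nodes, for the conductances $c$, with $\alpha(X)=1$ and $\alpha(O)=\alpha(Y)=0$. Define $\gamma$ on the faces by $\gamma(F_0)=0$ and $\eta_e(\gamma)=c_e\xi_e(\alpha)$. On horizontal edges put $m=\xi(\alpha)$ and
\[
m^\infty(b,d)=\frac{2b(h-b)}{h(b+d-1)(b+d)(b+d+1)},\qquad\mu^\infty=d(h+d)\,m^\infty,
\]
and let
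\[
\mathcal H=\sum_{e\text{ horizontal}}m_e\bigl(\log(1+c_e)+c_e\log(1+1/c_e)\bigr).
\]

\begin{lemma}\label{lm:mean}
Let $D=h^4$. Then $0<m\le m^\infty$ and $\mathcal H\ge\log h-Ch^{-3}\log^2h$, and for $b,d\ge1$,
\[
\alpha(b,j)=\frac{b(h-b)}{h(b+j)(b+j+1)}+O(h^{-3}),\qquad
\gamma[b,d]=\frac{d(h+d)}{h(b+d-1)(b+d)}+O(dh^{-3}).
\]
\end{lemma}
\begin{proof}
Let
\[
E(b,d)=\frac{b(h-b)}{h(b+d)}=\frac1h\Bigl(h+d-b-\frac{d(h+d)}{b+d}\Bigr),\qquad E(0,0)=1 .
\]
The main terms in the lemma are $E(b,j)-E(b,j+1)$ and $E(b,d)-E(b-1,d)+1/h$. Since $\Delta_dE=m^\infty$ and $-\Delta_bE=cm^\infty$, they satisfy $\eta=c\xi$ on the network with $D=\infty$.

Both $d(h+d)m$ and $\mu^\infty$ solve \eqref{eq:mu}, with the boundary value at $(0,1)$ changed to $h+1$. Their boundary values differ only at $d=D+1$, by at most $Ch/D$. The maximum principle gives $m>0$ and $0\le m^\infty-m\le C/(dD)$. The total current is the same between any two consecutive rows, so $\sum_j\alpha(b,j)=1-b/h$, and hence $\alpha(b,D)\le1/D$. Summing $m$ along rows gives the estimate for $\alpha$, and summing its vertical increments gives the estimate for $\gamma$.

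Put $A=\log(1+c)$ and $B=\log(1+1/c)$. Since $b(h-b)+d(h+d)=(b+d)(h-b+d)$, we have $\Delta_dA=\Delta_bB$. Also $A=0$ at $d=0$, and $B=E=0$ at $b\in\{0,h\}$ for $d\ge1$. Summing by parts over $0<b<h$ and $d\ge1$,
\[
\sum(A\,\Delta_dE-B\,\Delta_bE)=\sum_b\Bigl(1-\frac bh\Bigr)A(b,1)=\frac12\sum_b\log\frac{(b+1)(h-b+1)}{b(h-b)}=\log h .
\]
The left side is $\sum m^\infty(A+cB)$, and $A+cB\le C\log(h+d)$. Dropping the terms with $d>D$ and replacing $m^\infty$ by $m$ costs at most $Ch(\log^2D)/D$.
\end{proof}

Let $\nu$ be a multiple of $N$ such that $\nu\alpha$ and $\nu\gamma$ are integer valued. Call $s$ \emph{periodic} if each horizontal $s_e$ has a period consisting of $\nu m_e$ east steps and $\nu c_em_e$ north steps. Translating $z$ by $(\nu,0)$ then adds $(\nu\alpha,\nu\gamma)$ to $(u,v)$, so the word has period $\nu$.

\begin{lemma}\label{lm:decode}
The word of a periodic $s\in\mathcal T$ determines every $s_e$ up to a shift.
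\end{lemma}
\begin{proof}
Let $(u,v)$ and $(u',v')$ come from two periodic networks with the same word. Their differences are doubly periodic. Summing \eqref{eq:mono} over a period shows that $(u_p,v'_f)$ and $(u'_p,v_f)$ are dual pairs whenever $p$ and $f$ are incident.

For a node $p$, let $f_1,f_2$ be the faces of a vertical edge at $p$. By \eqref{eq:period}, $v_{f_1}-v_{f_2}$ is a periodic function plus a linear function with nonzero $y$-slope. So it jumps across every side of some bi-infinite path of sides that stays near a nonvertical line. Along this path $u_p-u'_p$ is a constant $a_p$. Dually, for a face $f$, take a vertical edge of $f$ with ends $p_1,p_2$. Some bi-infinite level line of $u_{p_1}-u_{p_2}$ stays near a nonvertical line, and along it $v_f-v'_f$ is a constant $a_f$.

Let $e$ be a horizontal edge from $p$ to $q$, with left face $f$ and right face $g$. The function $\zeta=v_f-v'_g$ is periodic in $y$ and has positive $x$-slope. For each integer $i$ there is thus a bi-infinite path of sides $\Gamma_i$, near a vertical line, that separates triangles with $\zeta\le i$ from triangles with $\zeta>i$. Along $\Gamma_i$ the functions $u_p,u_q,u'_p,u'_q$ have the same increments, so $\xi_e$ has a constant value $x_i$ there. Since $\Gamma_i$ meets the paths chosen for $p$ and $q$, we have $\xi'_e=x_i+a_p-a_q$ on it.

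Where $\Gamma_i$ crosses the line chosen for $g$ we have $\eta_e=\zeta-a_g$. Hence $S_e$ has a north step starting at $(x_i,i-a_g)$. Where it crosses the line chosen for $f$ we have $\eta'_e=\zeta-a_f$, so $S'_e$ has a north step starting at $(x_i+a_p-a_q,\,i-a_f)$. As $i$ is arbitrary, $S'_e$ is a translate of $S_e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:uniform}]
Keep $h$ fixed and let $s$ be uniform among the periodic elements of $\mathcal T$. By Stirling's formula there are $\exp(\nu\mathcal H+O(\log\nu))$ of them. By Lemma~\ref{lm:decode}, at most $\nu^{O(1)}$ of them give the same word. So $(w_1,\dots,w_\nu)$ has entropy at least $\nu\mathcal H-O(\log\nu)$. By Lemma~\ref{lm:stationary} and subadditivity, $(w_1,\dots,w_N)$ has entropy at least $N\mathcal H-o(1)$ as $\nu\to\infty$.

In this limit $s$ converges in law to the random network. Condition (M) can be verified from finitely many steps, so the letters converge in law too. Their relative entropy with respect to uniform letters is therefore at most $N(\log h-\mathcal H)\le Ch^{-2}\log^2h$. Pinsker's inequality finishes the proof.
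\end{proof}

\section{The dual pairs are almost planar}\label{sec:planar}
In this section we work in the random network with $h=N^a$ and $D=h^4$. Constants may depend on $\eps$ and $a$. We write $\Lambda$ for a constant times an absolute power of $\log N$, which may change from line to line. An event is \emph{overwhelming} if its complement has probability smaller than every power of $1/N$. We may intersect polynomially many such events.

For a lattice point $z=(x,y)$ in the window of Theorem~\ref{th:planar}, put
\[
\tilde u_{(b,j)}=u_{(b,j)}(z)-x\alpha(b,j)-\frac{by}h,\qquad\tilde v_{[b,d]}=v_{[b,d]}(z)-x\gamma[b,d]+\frac{dy}h .
\]
Then $\tilde u$ vanishes at the terminals. The subtracted terms satisfy $\eta=c\xi$, so
\[
\beta_e:=\eta_e(z)-c_e\xi_e(z)=\tilde\eta_e-c_e\tilde\xi_e .
\]

Fix a \emph{pole}, by which we mean a node or a face with both coordinates in $[\eps L/2,2L/\eps]$. For a node, let $g$ be its Green function for the conductances $c$, vanishing at the terminals, and put $\phi=-\xi(g)$. For a face, let $g^*$ be its Green function in the dual network, with conductances $1/c$, vanishing at $F_0$, and put $\phi=\eta(g^*)/c$. By \eqref{eq:tellegen}, in both cases
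\begin{equation}\label{eq:linear}
\text{the value of $\tilde u$ or $\tilde v$ at the pole}=\sum_e\phi_e\beta_e .
\end{equation}

Now $\beta_e$ is the change of $\eta-c_e\xi$ along $S_e$ between the solutions at $0$ and at $z$. We split it at the midpoints of the two marked steps:
\begin{equation}\label{eq:split}
\beta_e=-\pi_e(0)+M_e+\pi_e(z).
\end{equation}
By (M$'$), in the canonical orientation $\pi_e(z)$ is $-\frac12$ on the forest of $t(z)$ and $c_e/2$ off it. The term $M_e$ is the change between the midpoints, and it vanishes on vertical edges. We first estimate $\phi$ and then the two kinds of terms.

\subsection{The Green functions}
Give an edge the coordinates $(b,d)$ of its upper end if it is vertical and of its right end if it is horizontal. Put
\[
r_e=b+d,\qquad\bar b=\min(b,h+1-b),\qquad K_e=\frac{d+1}{\bar b}+\frac{\bar b}{d+1}.
\]
Call an edge \emph{near} if it lies in the box of radius $\rho_0=L/\log N$ around the pole. Let $R(p)$ be the effective resistance from a node to the terminals, and $R(f)$ the dual resistance from a face to $F_0$.

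\begin{lemma}\label{lm:green}
The following holds.
\begin{itemize}
\item[(a)] $R\le\Lambda K_e$ at both nodes and both faces of any edge $e$.
\item[(b)] $|\phi_e|+|c_e\phi_e|\le\Lambda$ for all $e$, and $\sum_eK_ec_e\phi_e^2\le\Lambda$.
\item[(c)] $c_e\phi_e^2\le\Lambda L^2/(L+r_e)^4$ on horizontal edges that are not near.
\end{itemize}
\end{lemma}
\begin{proof}
Consider an $A\times B$ rectangle of the square lattice, $B\le A$, with resistances at most $1$ in the long direction and at most $\varrho$ in the short one. The resistance from a corner to the opposite short side is at most $C(A/B+\varrho B/A)\log(2A)$. To see this, send a unit flow along a straight line whose slope is uniform in $[0,B/A]$. Its $i$th long step uses a given edge with probability at most $CA/(Bi)$, and its $i$th short step does so with probability at most $CB/(Ai)$. Now apply Thomson's principle \cite[Ch.~2]{LP}.

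For a node $(b,j)$, use a square reaching the nearer terminal row and extending to the right, or to the left if $j>D/2$. There $\varrho\le C\bar b/(j+1)$. For a face $[b,d]$, use a rectangle reaching $F_0$ and extending towards the middle row, with $A=d$ and $B=\min(d,h/4)$. There $\varrho\le Cd(h+d)/(\bar bh)$. This proves (a).

The energy $\sum c\phi^2$ equals $R$ at the pole, so it is at most $\Lambda$. The increments of a Green function are at most that resistance, and its currents are at most $1$. This gives the first claim in (b).

Both laws \eqref{eq:kirchhoff} hold away from the pole. Within distance $2\rho_0$ of it, $\psi$ and $\mu$ are each harmonic for conductances that agree up to a bounded factor. The square of such a function at the centre of a box is at most a constant times its mean square over the box \cite{Delmotte}. Hence $|\phi|\le\Lambda/L$ on the boundary of the near box. Outside the box, both $bd$ and $\mu^\infty$ are supersolutions of \eqref{eq:mu} with zero boundary values, so
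\[
|\mu|\le\Lambda\min(hbd/L^2,\ L\mu^\infty).
\]
Since $c\,(m^\infty)^2\le C/r^4$, this gives (c).

In particular $|\mu|\le\Lambda L\,b(h-b)/(hD)$ at $d=\lceil D/2\rceil$. To the right of this column we compare with the supersolution $b(h-b)(D+1-d)$ and get $|\mu(b,D)|\le\Lambda L\,b(h-b)/(hD^2)$. The sum of $\phi$ around $F_2$ is zero, that is, $\sum_b\psi(b,D)=0$. So \eqref{eq:kirchhoff} gives $|\psi(b,D)|\le\Lambda L/D^2$. Direct substitution shows that $1/(b+j)$ is superharmonic for $j<D$ in the network for $\psi$, and so are constants. Therefore $|\psi|\le\Lambda/(L+r)$ outside the box. The second claim in (b) now follows, because $K_e\le C$ on near edges and $\sum_eK_e/r_e^2\le C\log^2D$.
\end{proof}

\subsection{The contribution of the forests}
\begin{lemma}\label{lm:forest}
With overwhelming probability, $|\sum_e\phi_e\pi_e(z)|\le\Lambda$.
\end{lemma}
\begin{proof}
Consider any finite network with a root, and a spanning tree chosen with probability proportional to the product of its conductances $c$. Let $\omega$ be antisymmetric on directed edges with $|\omega|\le1$, and let $Z$ be its sum over the tree edges directed towards the root. We claim that
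\begin{equation}\label{eq:tree}
\log\bbE e^Z\le\sum_pR(p)\sum_{e\text{ out of }p}c_e(\omega_e+\omega_e^2).
\end{equation}
Let $\mathsf A_\omega$ be the matrix of the weights $ce^\omega$ between nonroot vertices, and let $\mathsf D_\omega$ be the diagonal matrix of their total outgoing weights. By the directed matrix-tree theorem, $\bbE e^Z=\det(\mathsf D_\omega-\mathsf A_\omega)/\det(\mathsf D_0-\mathsf A_0)$. We have
\[
\log\det(\mathsf D_\omega-\mathsf A_\omega)=\log\det\mathsf D_\omega-\sum_{i\ge1}\tfrac1i\tr(\mathsf D_\omega^{-1}\mathsf A_\omega)^i .
\]
Pairing each closed walk with its reversal shows that the traces do not increase when $\mathsf A_\omega$ is replaced by $\mathsf A_0$. So $\mathsf D_\omega-\mathsf A_0$ is positive definite and its determinant is at least that of $\mathsf D_\omega-\mathsf A_\omega$. Concavity of $\log\det$ gives $\log\bbE e^Z\le\tr[(\mathsf D_0-\mathsf A_0)^{-1}(\mathsf D_\omega-\mathsf D_0)]$. The diagonal entries of the inverse are the resistances $R(p)$, and \eqref{eq:tree} follows.

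By Lemma~\ref{lm:stationary}, the forest of $t(z)$ is such a tree once the terminals are identified, and its complement is such a tree in the dual network. Up to signs, $2\sum\phi_e\pi_e(z)$ is the sum of $\phi$ over the first tree plus the sum of $c\phi$ over the second. Apply \eqref{eq:tree} to $\pm\phi/\Lambda$ and to $\pm c\phi/\Lambda$. The linear terms cancel at every nonroot vertex except the pole, so both right sides are bounded, by Lemma~\ref{lm:green}(a),(b). Markov's inequality completes the proof.
\end{proof}

\subsection{The contribution of the staircases}
Write $k_e=k_e(z)$. These indices depend on all the steps in a complicated way, but they can be treated like stopping times. Sums involving $k_e$ are over horizontal edges.

\begin{lemma}\label{lm:noise}
With overwhelming probability,
$|\sum\phi_eM_e|\le\Lambda\bigl(1+\sum c_e\phi_e^2|k_e|\bigr)^{1/2}$.
\end{lemma}
\begin{proof}
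Let $Z_e(i)$ be $1$ if step $i$ goes north and $-c_e$ otherwise. For $i\ne0$ these variables are independent, with mean zero and variance $c_e$. Let $M_e^+$ be the sign of $k_e$ times the sum of $Z_e(i)$ over $i$ between $0$ and $k_e$, including $k_e$ but not $0$. Define $M_e^-$ in the same way, including $0$ but not $k_e$. Then $M_e=(M_e^++M_e^-)/2$.

Condition on the steps of index $0$. Tilt the law of $Z_e(i)$ by $e^{\theta\phi_eZ_e(i)}$ for $i>0$ and by $e^{-\theta\phi_eZ_e(i)}$ for $i<0$. By (M$'$), the event that the vector $(k_e)$ takes a given value depends only on the steps with indices between $0$ and $k_e$. The tilted probabilities of these events add up to $1$. For $|\theta|\le1/\Lambda$, Lemma~\ref{lm:green}(b) gives $\bbE e^{\pm\theta\phi_eZ_e(i)}\le e^{\theta^2c_e\phi_e^2}$. Therefore
\[
\bbE\exp\Bigl(\theta\sum\phi_eM_e^+-\theta^2\sum c_e\phi_e^2|k_e|\Bigr)\le1 .
\]
Apply Markov's inequality for $\theta=\pm2^{-i}/\Lambda$, $0\le i\le\log^2N$, and take the best value. (The indices $k_e$ are polynomially bounded; see the next proof.) This proves the bound for $M^+$. Replacing $(s,z)$ by $(\vartheta_zs,-z)$ turns $M^+$ into $-M^-$, so the bound for $M^-$ follows from Lemma~\ref{lm:stationary}.
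\end{proof}

Let $\mathcal E$ be the event that $w_1,\dots,w_N$ has no strictly increasing subsequence longer than $3L$.

\begin{lemma}\label{lm:steps}
On the intersection of $\mathcal E$ with an overwhelming event, $\sum_{r_e\le\rho}|k_e|\le\Lambda\rho^4/L^2$ for all $\rho\ge8L$.
\end{lemma}
\begin{proof}
The edge at $X$ has an alternating staircase, so $v_{F_1}$ jumps by at most $1$ across a vertical side. By the proof of Lemma~\ref{lm:word}, so does every $v_f$. With \eqref{eq:period} we get
\begin{equation}\label{eq:trivial}
|u_{(b,j)}(z)|\le C(N+b),\qquad|v_{[b,d]}(z)|\le C(N+d).
\end{equation}
Since $|k_e|\le|\xi_e|+|\eta_e|+1$, we have $|k_e|\le C(N+r_e)$. This settles $\rho>N$, so let $\rho\le N$.

We first show that $|\tilde u_p|\le C\rho$ for $p=(b,j)$ with $\rho-1\le b+j\le2\rho+1$. By \eqref{eq:period} and Lemma~\ref{lm:mean} it suffices to bound $u_p(N,0)$. Let $d=j+1$ and $f=[b,d]$. The boundary of each set $\{v_f>i\}$ crosses the strip $0\le x\le N$ as a directed path of sides. Each occupied diagonal lies on at most one of these paths, and the paths repeat after $d$ levels. So one of them contains at most $N/d$ occupied diagonals. Say it runs from $(0,y_0)$ to $(N,y_1)$, and put $H=\lfloor y_1/h\rfloor-\lfloor y_0/h\rfloor\ge0$. On $\mathcal E$ it contains at most $3L(H+1)$ occupied diagonals. Along the path $u_p$ increases only on those diagonals, so
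\[
u_p(N,0)+b(H-1)\le\min\bigl(N/d,\ 3L(H+1)\bigr).
\]
If $b\ge3L$ the second bound gives $u_p(N,0)\le2b$. Otherwise $d\ge L$ and the first gives $u_p(N,0)\le b+L$.

For $r_e\le3N$ we have $c_e+1/c_e\le CK_e$. On horizontal edges, Bernstein's inequality and a union bound over the values of $k_e$ give $|\beta_e|\le\Lambda(\sqrt{c_e|k_e|}+1+c_e)$ with overwhelming probability. On vertical edges $|\beta_e|\le1$. We also have $|k_e|\le(1+c_e)|\xi_e|+|\beta_e|+1$ and $(1+c_e)m_e\le C/r_e^2$. Hence
\begin{equation}\label{eq:k}
|k_e|\le C\sqrt{K_ec_e}\,|\tilde\xi_e|+\Lambda K_e+CN/r_e^2,\qquad\beta_e^2/c_e\le\Lambda(|k_e|+K_e)
\end{equation}
on horizontal edges, and consequently $\beta_e^2/c_e\le\delta c_e\tilde\xi_e^2+\Lambda(K_e+N/r_e^2)$ on all edges, for any fixed $\delta>0$.

Let $\chi(b,j)$ be $1$ for $b+j\le\rho$, $0$ for $b+j\ge2\rho$, and linear in between. Let $\chi_e^2$ be the mean of $\chi^2$ over the ends of $e$. Apply \eqref{eq:tellegen} to $\chi^2\tilde u$ and $\tilde v$, substitute $\tilde\eta=c\tilde\xi+\beta$, and use the Cauchy--Schwarz inequality. Since $|\tilde u|\le C\rho$ where $\chi$ varies,
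\[
\sum_e\chi_e^2c_e\tilde\xi_e^2\le C\sum_{r_e\le2\rho+1}c_e+C\sum_e\chi_e^2\beta_e^2/c_e .
\]
The sums of $K_e$ and of $N/r_e^2$ over $r_e\le2\rho+1$ are at most $\Lambda\rho^2$. Taking $\delta$ small, we get $\sum_{r_e\le\rho}c_e\tilde\xi_e^2\le\Lambda\rho^2$. By \eqref{eq:k}, $\sum_{r_e\le\rho}|k_e|\le\Lambda\rho^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:planar}]
For independent letters, $\mathcal E$ is overwhelming by a first moment bound. By Theorem~\ref{th:uniform} we can couple so that, with probability at least $1-N/h$, the given letters are those of the random network, $\mathcal E$ holds, and the conclusions of Lemmas~\ref{lm:forest}--\ref{lm:steps} hold for all poles and all $z$ in the window.

By Lemmas~\ref{lm:green}(c) and~\ref{lm:steps}, summed over dyadic $\rho$, the edges that are not near contribute at most $\Lambda$ to $\sum c_e\phi_e^2|k_e|$. On near edges $|k_e|\le|\tilde\xi_e|+|\tilde\eta_e|+C$. Let $I=\lceil2\log\log N\rceil$. For $0\le i\le I$, let $A_i$ be $1$ plus the maximum of $|\tilde u|$ and $|\tilde v|$ over the nodes and faces within distance $2(I-i)\rho_0+1$ of $[\eps L,L/\eps]^2$. All of these are poles. Combining \eqref{eq:linear} and \eqref{eq:split} with Lemmas~\ref{lm:green}(b), \ref{lm:forest} and~\ref{lm:noise}, we obtain
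\[
A_{i+1}\le\Lambda\sqrt{A_i},
\]
with the same $\Lambda$ for all $i$. By \eqref{eq:trivial}, $A_0\le CN$. Hence $A_I\le\Lambda^2A_0^{2^{-I}}\le C\Lambda^2$.

Round $b$ and $d$ to integers and take the pair $(u_{(b,d)},v_{[b,d]})$. It is a dual pair without flips by Lemmas~\ref{lm:word} and~\ref{lm:noflip}. By Lemma~\ref{lm:mean}, $x\alpha$ and $x\gamma$ differ by $O(1)$ from the terms in the theorem. The two triangles of a cell have values of $v$ that differ by at most $1$, so the estimate holds on all triangles.
\end{proof}

\section{Maximal unions in the diamond are rigid}\label{sec:diamond}
In this section we prove Theorem~\ref{th:main}, by comparing an optimizer in the diamond with almost planar pairs of slightly different slopes.

Let $N=2n$, $L=\sqrt N$ and $h=N^{a'}$, with a large integer $a'$. Sample $N$ uniform points $(x_i,y_i)$ in the unit square, numbered from left to right, and put $w_i=\lceil hy_i\rceil$. Outside an event of probability $O(N^2/h)$, the conclusion of Theorem~\ref{th:planar} holds with $\eps/2$ in place of $\eps$, the letters are distinct, no point is within $2/h$ of the boundary of the square or of $\Diamond$, and $|x_i-i/N|\le(\log N)/L$ for all $i$. Exactly $n$ points fall in $\Diamond$ with probability of order $1/L$. So it suffices to derive (a) and (b) from these properties.

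Let $Q$ be the union of the cells whose north-east corner $(i,j)$ has $(x_i,j/h)\in\Diamond$. Its occupied diagonals correspond to the points in $\Diamond$. Its columns are nested intervals that first grow and then shrink, so its boundary consists of four staircases. The SW arc runs from the top of the leftmost vertical boundary segment to the right end of the lowest horizontal one. The NE arc runs from the left end of the highest horizontal segment to the bottom of the rightmost vertical one. The NW and SE arcs form the rest. We use the coordinates
\[
s=\frac iN+\frac jh-\frac12,\qquad t=\frac iN-\frac jh+\frac12 .
\]
Up to $O((\log N)/L)$, the SW, NE, NW and SE arcs lie at $s=0$, $s=1$, $t=0$ and $t=1$.

Call a function $U$ on the lattice points of $Q$ \emph{feasible} if $\nabla U\ge0$ on the sides of $Q$, with $U=0$ on the SW arc and $U=k$ on the NE arc. Its \emph{score} is $\sum o\min(\nabla U,1)$. Any increasing chain of diagonals in $Q$ lies on a directed path in $Q$ from the SW arc to the NE arc. So the points where an integer feasible $U$ increases form a $k$-decreasing set. Conversely, let $P$ be $k$-decreasing, and define $\kappa'_P$ like $\kappa_P$ but with north-east quadrants. Evaluate both at a lattice point by using the cells in its quadrants. Then $\kappa_P$, reset to $k$ on the NE arc, and $k-\kappa'_P$, reset to $0$ on the SW arc, are feasible and increase at all points of $P$. Real feasible functions score no more than integer ones, since the score of $U$ is the mean score of $\lfloor U+\theta\rfloor$ over $\theta\in[0,1]$. So the best score is $\lambda_1+\dots+\lambda_k$.

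Let $U$ be any integer optimizer. Linear programming duality gives supergradients on the sides of $Q$ that form a flow with no divergence off the SW and NE arcs. By planarity this flow is $\nabla V$, where $V=0$ on the triangles just outside the NW arc and $V$ is a constant $l_k$ just outside the SE arc. Thus $(U,V)$ is a dual pair on $Q$, and Lemma~\ref{lm:compare} applies there. The total flow $l_k$ is a supergradient of the best score as a function of $k$, so
\begin{equation}\label{eq:flux}
\lambda_{k+1}\le l_k\le\lambda_k .
\end{equation}

Let $M$ be a power of $\log N$ that bounds the errors in Theorem~\ref{th:planar} and exceeds $\log^2N$. Up to additive constants and errors $M$, that theorem provides the following pairs, for $|\tau|/L$ and $|\theta|$ below a small constant:
\[
\begin{array}{lll}
(b,d)=(k,\ L-k): & u\approx ks, & v\approx(L-k)t;\\[2pt]
(b,d)=(k-\tau,\ L-k+\tau): & u'\approx(k-\tau)s, & v'\approx(L-k+\tau)t;\\[2pt]
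(b,d)=e^\theta(k,\ L-k): & u'\approx k(s\cosh\theta-t\sinh\theta), & v'\approx(L-k)(t\cosh\theta-s\sinh\theta).
\end{array}
\]
We normalize the first pair so that its additive constants are $O(1)$.

\begin{proof}[Proof of Theorem~\ref{th:main}(a)]
Take the second pair with $\tau=10M$. Then $U-u'$ is larger everywhere on the NE arc than anywhere on the SW arc, so one of its level lines runs from the NW arc to the SE arc. Lemma~\ref{lm:compare}(a) gives $l_k\le L-k+CM$. With $\tau=-10M$ a level line runs the other way, and $l_k\ge L-k-CM$. By \eqref{eq:flux}, $l_k\le\lambda_k\le l_{k-1}$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}(b)]
We will show that every integer optimizer satisfies
\begin{equation}\label{eq:upper}
U\le u+CM\log N .
\end{equation}
Apply this to the two optimizers built from a maximal $P$. By monotonicity, we get $\kappa_P\le k(x+y-\frac12)+CM\log N$ and $\kappa'_P\ge k(\frac32-x-y)-CM\log N$ on $\Diamond$. The second bound, for the sample rotated by half a turn, is the missing lower bound on $\kappa_P$.

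Fix a lattice point $z$ of $Q$. For noninteger $\ell$, let $A(\ell)$ be the component of $z$ in $\{U-u>\ell\}\subset Q$. We consider only levels $\ell\ge\ell_0$, where $\ell_0$ is about $10M$, so that $A(\ell)$ avoids the SW and NE arcs. We will raise $\ell$ by $O(M)$ at a time, $O(\log N)$ times. If $A(\ell)$ becomes empty on the way, we are done.

Since $(u,v)$ has no flips, $A(\ell_0)$ meets the NW arc or the SE arc. It is cut off from the SW and NE arcs by one level line, or by two if it meets both arcs. Call these its \emph{outer lines}. Their ends lie on the NW and SE arcs, where $V-v=O(M)$ by the proof of (a). By Lemma~\ref{lm:compare}(a), $V-v=O(M)$ all along them. A component of $\{V-v>CM\}$ in the region they cut off would be a flip. Hence
\begin{equation}\label{eq:V}
V-v\le CM\quad\text{on all triangles meeting the closure of }A(\ell_0).
\end{equation}

Suppose that $s$ and $t$ both vary by at most $r$ on $A(\ell)$, where $r\ge C_2M/L$. Let $\zeta$ be one of $\pm s,\pm t$. We can choose a tilted pair $(u',v')$ such that $v'-v$ differs on $A(\ell)$ from $(C_1M/r)\zeta$ by a constant and an error at most $3M$. Here $C_1$ is a large constant, and $C_2$ is then chosen so large that the tilt is admissible and the terms with $\cosh\theta-1$ contribute at most $M$. Add an integer to $u'$ so that $u\le u'\le u+C_3M$ on the closure of $A(\ell)$. The component $A'$ of $z$ in $\{U-u'>\ell\}$ then satisfies
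\[
A(\ell+C_3M)\subseteq A'\subseteq A(\ell),
\]
and it meets the NW or SE arc, since $(u',v')$ has no flips. Let $\Gamma$ be an outer line of $A'$, ending at the point $q$. By Lemma~\ref{lm:compare}(a) and \eqref{eq:V},
\[
v'-v=(V-v)-(V-v')\le CM-(V-v')(q)\le(v'-v)(q)+2CM\quad\text{on }\Gamma,
\]
where values at $q$ are taken just outside $Q$. The constant $C$ does not depend on $C_1$. So for $C_1$ large,
\begin{equation}\label{eq:cut}
\zeta\le\zeta(q)+r/10\quad\text{on }\Gamma .
\end{equation}

First use this with $r=2$ and $\zeta=t$. If $A'$ met both arcs, one of its outer lines would run from the SE arc to the NW arc, contradicting \eqref{eq:cut}. So from now on our components meet only one arc. Say it is the NW arc; for the SE arc all signs below are reversed. A component $A'$ is then enclosed by its outer line and a piece of the arc, and $q$ is the end of that piece with the larger value of $s$.

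Now apply \eqref{eq:cut} three times in a row, raising $\ell$ by $C_3M$ each time. With $\zeta=t$ we confine the component to $t\le r/5$. With $\zeta=-s$ we confine it to $s\ge s(q)-r/5$, and it meets the arc only where $s\le s(q)$. With $\zeta=s$ the new endpoint $q'$ has $s(q')\le s(q)$, so we confine it to $s\le s(q)+r/5$. Thus $s$ and $t$ vary by at most $r/2$ on $A(\ell+3C_3M)$.

After $O(\log N)$ rounds we reach a level $\ell\le CM\log N$ with $r<C_2M/L$. Follow directed sides of $Q$ from $z$ towards the NE arc, and let $z'$ be the first lattice point outside $A(\ell)$. Then
\[
U(z)\le U(z')\le u(z')+\ell\le u(z)+\ell+CM,
\]
which proves \eqref{eq:upper}.
\end{proof}

\section{Open problems}\label{sec:open}
We have not tried to minimize the exponent $C$, and we have proved no lower bound. A heuristic evaluation of the quadratic term in \eqref{eq:tree}, for the forest and for the dual tree, suggests a squared logarithm whose amplitude depends on the density of the chains.

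\begin{quest}
Let $k/\sqrt{2n}\to\sigma\in(0,1)$, let $z\in\Diamond$ be fixed, and let $\kappa(z)$ be the minimum of $\kappa_P(z)$ over the maximal $k$-decreasing subsets $P$. Is the variance of $\kappa(z)$ asymptotic to $\dfrac{\log^2n}{64\pi^2(1-\sigma)}$?
\end{quest}

Our estimates also leave out the two ends of the triangle, where $k$ or $\sqrt{2n}-k$ is $o(\sqrt n)$. Finally, Section~\ref{sec:diamond} uses that the limit surface of the diamond is a plane.

\begin{quest}
For a smooth positive density, do the surfaces of maximal unions stay within a power of $\log n$ of their limit, in the region where the limit surface is smooth and picks up a proportion of the points strictly between $0$ and $1$?
\end{quest}

\end{document}
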